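# Milnor fibers of arrangements: trivial monodromy from rank five on, uniform bounds, and the uniqueness of the Hesse net

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be the Milnor fiber of an arrangement of $n$ complex hyperplanes of rank $\ell$. We prove that the monodromy acts trivially on $H^1(F,\mathbb C)$ whenever $\ell\ge5$, which is sharp, and that $H_1(F,\mathbb Z)\cong\mathbb Z^{n-1}$ whenever $\ell\ge 6$. For every $\ell\ge3$ we prove $b_1(F)\le n+35$. We also prove Yuzvinsky's conjecture that the Hesse configuration is the only $4$-multinet, and we classify the multinets of rank at least four.

## 1. Introduction

Let $\mathcal A$ be a central arrangement of $n$ distinct complex hyperplanes, with defining linear forms $f_1,\dots,f_n$. Its rank $\ell$ is the dimension of $V=\operatorname{span}(f_i)$. Let $M$ be the complement and $F=\{\prod f_i=1\}$ the Milnor fiber. The monodromy $\rho$ acts on $H^1(F,\mathbb C)$ with characteristic polynomial
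$$(t-1)^{n-1}\prod_{1<N\mid n}\Phi_N(t)^{e_N},$$
where $\Phi_N$ is the $N$-th cyclotomic polynomial. We put $e_N=0$ if $N\nmid n$.

Let $\nu\in H^1(M,\mathbb F_p)$ be the sum of the standard generators, and let $\beta_p$ be the dimension of the first cohomology of the Aomoto complex $(H^*(M,\mathbb F_p),\nu\cup)$. Papadima and Suciu [PS1, Theorem 11.3] proved
$$e_{p^s}\le\beta_p. \tag{1}$$
We call a rank one local system on $M$ *full* if its monodromy around every hyperplane is different from $1$.

We identify $\mathcal A$ with $\{1,\dots,n\}$. A *flat* always means a flat of rank two, viewed as a subset $X\subset\mathcal A$, and we write $m_X=|X|$. Any two elements lie in exactly one flat.

A *$k$-multinet*, for $k\ge3$, is a partition of $\mathcal A$ into $k$ nonempty classes together with positive weights on $\mathcal A$, such that every flat meeting two classes has the same total weight in all $k$ classes. This includes the multinets of Falk and Yuzvinsky [FY], which describe the components of the first resonance variety and the pencils with $k$ completely reducible fibers.

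### Previous results

The central problem is to determine the $e_N$. Libgober [Li] and Bailet–Yoshinaga [BY] proved vanishing theorems under conditions on the multiplicities along one line. Papadima and Suciu [PS2] solved the problem when all $m_X\le3$. They conjectured that for $\ell\ge3$ one has $e_2=e_4=\beta_2$, $e_3=\beta_3$, and $e_N=0$ for all other prime powers. Reflection arrangements are treated in [MPP]. Yoshinaga [Yo] found an arrangement of rank three with $e_2\ne\beta_2$ and with torsion in $H_1(F,\mathbb Z)$.

The strongest general result is the recent theorem of Xie, Yu and Zheng [XYZ]: if $\ell\geq 3$, then $e_N=0$ for $N\ge6$, and also for $N=5$ if $\mathcal A$ is real. To my knowledge, it was not known whether the remaining $e_N$ are bounded, or whether large rank alone forces them to vanish.

For multinets of rank $\ell\ge3$, Stipins [St] and Yuzvinsky [Yu1] proved $k\le4$. Pereira and Yuzvinsky [PY] proved $\ell\le5$, and $k=3$ if $\ell\ge4$. They also gave related bounds for positive-dimensional components of characteristic varieties. One family was known in rank four and no example in rank five [BaY].

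Yuzvinsky conjectured that the Hesse configuration is the only $4$-multinet [Yu2, Conjecture 4.3]. A proof for nets was announced by Bassa and Kişisel in 2020 and, to my knowledge, withdrawn. The conjecture is stated as open in the 2026 survey [Fa].

### New results

**Theorem A.**

1. If $\ell\ge5$, then $\rho$ acts trivially on $H^1(F,\mathbb C)$, so $b_1(F)=n-1$. Moreover $\beta_p=0$ for all primes $p$.
2. If $\ell=4$, then $e_N=0$ for $N\ne3$, and $\beta_p=0$ for $p\ne3$.
3. If $\ell\ge6$, then $H^1(M,\mathcal L)=0$ for every full rank one local system $\mathcal L$ over any field, and $H_1(F,\mathbb Z)\cong\mathbb Z^{n-1}$.

Part 1 solves the monodromy problem in degree one, and proves the Papadima–Suciu conjecture, in every rank $\ge5$. It is sharp, because the rank four arrangement $\mathcal A(m,m,4)$ defined by $\prod_{1\le i<j\le4}(z_i^m-z_j^m)$, $m\ge2$, has $e_3=1$ [MPP].

**Theorem B.** Let $\ell\ge3$.

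1. Every full complex rank one local system satisfies $\dim H^1(M,\mathcal L)\le7$.
2. We have $e_2\le2$, $e_3\le4$, $e_4\le7$ and $e_5\le3$. Consequently $n-1\le b_1(F)\le n+35$.

Thus, up to powers of $t-1$, only finitely many polynomials occur as Alexander polynomials of line arrangements that are not pencils.

**Theorem C.** If an arrangement of rank $\ell\ge3$ carries a $k$-multinet, then
$$(k-2)(\ell-2)\le2 .$$
In the two cases of equality all weights are equal, and up to a linear change of coordinates the following hold.

1. If $k=4$, the classes are the four triangles in the Hesse pencil spanned by $z_1z_2z_3$ and $z_1^3+z_2^3+z_3^3$.
2. If $\ell=4$, then $\mathcal A=\mathcal A(m,m,4)$ for some $m\ge2$, and the classes are the three products $(z_a^m-z_b^m)(z_c^m-z_d^m)$ with $\{a,b,c,d\}=\{1,2,3,4\}$.

By [FY], every non-local component of a first resonance variety therefore has dimension two, unless it comes from a Hesse subarrangement.

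We do not decide whether $b_1(F)$ is combinatorially determined in ranks three and four, or whether $e_5$ always vanishes in rank three. The constants in Theorem B, other than $e_2\le 2$, are probably not optimal.

### Methods

We put the forms $f_i$ in radial isotropic position, in the sense of Barthe [Ba] and Forster [Fo]. De Borbon and Panov [dBP] used this normalization and the frame potential to study Hirzebruch-type inequalities. Related scaling arguments appear in [DSW]. Our new step is to split the frame potential according to a coloring.

The other ingredient is the Hodge index inequality of [XYZ]. We extend it to all full local systems over all fields, by a covering argument in the spirit of Nori [No]. We then refine it so that it detects the dimension of the cohomology.

## 2. Isotropic position

Fix weights $x_i>0$, and write $x(J)=\sum_{i\in J}x_i$. The following form of the Barthe–Forster lemma needs no stability hypothesis.

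**Lemma 2.1.** There are a proper subspace $W\subset V$ and a Hermitian inner product on $V/W$ with the following property. Put $I=\{i:f_i\notin W\}$ and $r=\dim V/W$. For $i\in I$, let $P_i$ be the orthogonal projection onto the line spanned by the image of $f_i$. Then
$$\sum_{i\in I}x_iP_i=\lambda\,\mathrm{Id},\qquad \lambda=\frac{x(I)}r\le\frac{x(\mathcal A)}\ell .$$

*Proof.* Among the proper subspaces minimizing $x(I)/r$, choose $W$ of maximal dimension. Comparison with the zero subspace gives the inequality. Let $\bar f_i$ be the image of $f_i$. For every subspace $0\ne Z\subsetneq V/W$, the $\bar f_i$ outside $Z$ have total weight greater than $\lambda\operatorname{codim}Z$.

Fix any Hermitian norm, and put $\Psi(g)=\sum_{i\in I}x_i\log\|g\bar f_i\|$ for $g\in SL(V/W)$. Let $A\ne0$ be traceless and Hermitian, with eigenvalues $\alpha_1<\dots<\alpha_q$. Let $Z_j$ be the sum of its first $j$ eigenspaces. The function $s\mapsto\Psi(e^{sA})$ is convex, and its slope at $+\infty$ is
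$$\alpha_1\lambda r+\sum_{j<q}(\alpha_{j+1}-\alpha_j)\,x(\{i:\bar f_i\notin Z_j\})>\lambda\operatorname{tr}A=0 .$$
By convexity and compactness of the unit sphere, $\Psi(e^A)>\Psi(1)$ whenever $\|A\|$ is large. By polar decomposition, $\Psi$ attains its minimum at some $g$.

Use the norm $v\mapsto\|gv\|$. Vanishing of the derivative at $g$ says that $\sum x_iP_i$ is orthogonal to all traceless Hermitian operators. Hence it is scalar, and its trace is $x(I)$. ∎

Put $t_{ij}=\operatorname{tr}(P_iP_j)\ge0$ for $i,j\in I$. A flat that meets $I$ is of one of two kinds.

* It is *whole* if $X\subset I$. The images of its forms span a space of dimension at most two. Identifying $\mathbb{CP}^1$ with the round sphere, we get unit vectors $u_i\in\mathbb R^3$, $i\in X$, with $t_{ij}=\frac12(1+u_i\cdot u_j)$.
* It is *cut* if exactly one of its elements is outside $I$. The remaining images are then proportional, so $t_{ij}=1$ on $X\cap I$.

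Now color $\mathcal A$ with $k$ colors, with classes $\mathcal A_\alpha$. Let $B_X$ be the sum of $x_ix_jt_{ij}$ over ordered pairs in $X\cap I$ of different colors. Let $C_X$ be the same sum over ordered pairs of distinct elements of the same color. Both are nonnegative.

For a whole flat, put $a_\alpha=x(X\cap\mathcal A_\alpha)$ and $v_\alpha=\sum_{i\in X\cap\mathcal A_\alpha}x_iu_i$, so that $|v_\alpha|\le a_\alpha$. Expanding gives
$$2B_X=\sum_{\alpha\ne\beta}a_\alpha a_\beta+\Big|\sum_\alpha v_\alpha\Big|^2-\sum_\alpha|v_\alpha|^2,\qquad
2C_X=\sum_\alpha\big(a_\alpha^2+|v_\alpha|^2\big)-2\sum_{i\in X}x_i^2. \tag{2}$$
In particular, a whole flat satisfies
$$B_X+C_X\ge\tfrac12x(X)^2-\sum_{i\in X}x_i^2. \tag{3}$$

Put $\Sigma_\alpha=\sum_{i\in I\cap\mathcal A_\alpha}x_iP_i$. The square of $\sum_\alpha\Sigma_\alpha=\lambda\,\mathrm{Id}$ has trace $\lambda x(I)$. Removing the terms with $i=j$ gives
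$$\sum_X(B_X+C_X)<\lambda\,x(I). \tag{4}$$
Removing all terms with $i,j$ of the same color, and applying Cauchy–Schwarz, gives
$$\sum_XB_X=\lambda\,x(I)-\sum_\alpha\operatorname{tr}\Sigma_\alpha^2\le\frac{k-1}k\,\lambda\,x(I). \tag{5}$$
Equality holds in (5) only if $\Sigma_\alpha=\frac\lambda k\mathrm{Id}$ for all $\alpha$.

## 3. Multinets: proof of Theorem C

Color $\mathcal A$ by the classes of the multinet and use its weights. Call a flat meeting two classes a *base flat*, and let $a_X$ be its weight in each class.

If $i\in\mathcal A_\alpha$, the base flats through $i$ partition every other class. Hence $\sum_{X\ni i}a_X=x(\mathcal A_\beta)$ for all $\beta\ne\alpha$. Since $k\ge3$, all classes have the same weight, which we normalize to $1$. Thus $\lambda\le k/\ell$.

For a whole base flat, (2) gives
$$B_X\ge\tfrac12k(k-2)a_X^2=\tfrac{k-2}2\,a_X\,x(X\cap I).$$
For a cut base flat we have the strictly better bound $B_X\ge(k-2)a_X\,x(X\cap I)$. Summing over base flats and using (5), we obtain
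$$\frac{k-2}2\,x(I)\le\sum_XB_X\le\frac{k-1}\ell\,x(I).$$
This is the inequality $(k-2)(\ell-2)\le2$.

Suppose equality holds. Then no base flat is cut. If $I\ne\mathcal A$, some element of $I$ and some element outside $I$ would have different colors, and they would span a cut base flat. So $I=\mathcal A$. Since $\lambda=k/\ell$, we get $W=0$.

Equality also gives $\Sigma_\alpha=\mathrm{Id}/\ell$. In each base flat it gives $|v_\alpha|=a_X$ and $\sum v_\alpha=0$. Since $W=0$, distinct elements of a flat have distinct vectors $u_i$. Therefore each base flat has exactly one element of each color. It follows that all weights are equal, that all classes have the same size $d$, and that
$$\sum_{i\in X}u_i=0\quad\text{for every base flat }X. \tag{6}$$

### The case $k=4$, $\ell=3$

Let $Q_\alpha$ be the product of the forms of color $\alpha$. The plane curves $Q_1=0$ and $Q_2=0$ meet transversally in $d^2$ points, and $Q_3,Q_4$ vanish at these points. By Max Noether's theorem, the four $Q_\alpha$ lie in a pencil.

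At a base point, $dQ_\alpha$ is a nonzero multiple of the form of color $\alpha$ vanishing there. So the four forms of a base flat have the same cross-ratio as $Q_1,\dots,Q_4$ in the pencil. This constancy of the cross-ratio is known; see [KNP].

Label the elements of a base flat by their colors, and put $\delta_{\alpha\beta}=1-t_{\alpha\beta}$. This is the squared modulus of the determinant of the two corresponding unit vectors in $\mathbb C^2$. By (6),
$$\delta_{12}=\delta_{34},\quad\delta_{13}=\delta_{24},\quad\delta_{14}=\delta_{23},\quad\delta_{12}+\delta_{13}+\delta_{14}=2 .$$
Hence $\delta_{12}/\delta_{13}$ and $\delta_{12}/\delta_{14}$ are moduli of cross-ratios, and the $\delta_{\alpha\beta}$ do not depend on the base flat. So for all $i\in\mathcal A_\alpha$ and $j\in\mathcal A_\beta$ with $\alpha\ne\beta$,
$$t_{ij}=\operatorname{tr}(\Sigma_\alpha\Sigma_\beta)=\tfrac13 .$$

Let $T_\alpha$ be the real span of the operators $P_i-\frac13\mathrm{Id}$, $i\in\mathcal A_\alpha$. We have shown that the four spaces $T_\alpha$ are mutually orthogonal. They lie in the $8$-dimensional space of traceless Hermitian operators on $V$.

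Since $\Sigma_\alpha$ is invertible, $\mathcal A_\alpha$ contains three independent forms. Their projections are linearly independent, so $\dim T_\alpha\ge2$. Hence every $T_\alpha$ has dimension exactly $2$, and every $P_i$ of color $\alpha$ is a linear combination of these three projections. The rank of such a combination is its number of nonzero coefficients. Therefore $d=3$. Since $\Sigma_\alpha=\frac13\mathrm{Id}$, each class is an orthogonal basis of $V$.

Take the first class as orthonormal coordinates $z_1,z_2,z_3$. Each form in the second class has three coefficients of equal modulus. After changing the phases of the coordinates, one of these forms is $z_1+z_2+z_3$. Orthogonality forces the other two to be multiples of $z_1+\zeta z_2+\zeta^2z_3$ with $\zeta=e^{\pm2\pi\sqrt{-1}/3}$.

So, up to scalars, $Q_1=z_1z_2z_3$ and $Q_2=z_1^3+z_2^3+z_3^3-3z_1z_2z_3$. These span the Hesse pencil, which has exactly four singular members.

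### The case $k=3$, $\ell=4$

Let $s_i=\mathrm{Id}-2P_i$, and write $[i]$ for the line $\mathbb Cf_i$. For a base flat $\{i,j,h\}$, the reflection $s_i$ acts on the sphere as the half-turn about $u_i$. By (6) it exchanges $[j]$ and $[h]$. So $s_i$ exchanges the two classes not containing $i$.

Let $i'$ have the color of $i$, and choose a base flat $\{i',j,h\}$. Write $s_i[j]=[j']$ and $s_i[h]=[h']$. Then
$$s_i[i']=s_is_j[h]=s_{j'}[h'].$$
This line belongs to $\mathcal A$, because $j'$ and $h'$ have different colors. So the group $G=\langle s_1,\dots,s_n\rangle$ permutes $\mathcal A$.

An element of $G$ fixing all lines $[i]$ is scalar on the span of each base flat, and hence scalar on $V$. Its determinant is $\pm1$. Thus $G$ is a finite reflection group.

Each orbit of reflecting hyperplanes of $G$ defines a linear character that is nontrivial on exactly those reflections whose hyperplane is in the orbit [OT, Chapter 6]. So every orbit contains the hyperplane of a generator, and $\mathcal A$ is the reflection arrangement of $G$.

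Coloring the three classes by $\mathbb F_3$ shows that $\beta_3\ne0$; see (7) below. By [MPP, Theorem 1.2(3)], the only reflection arrangements of rank four with $\beta_3\neq0$ are the $\mathcal A(m,m,4)$.

Finally, for $\{a,b,c,d\}=\{1,2,3,4\}$, a factor of $z_a^m-z_b^m$ and a factor of $z_c^m-z_d^m$ form a flat with two elements. They must have the same color, and this determines the partition. ∎

## 4. Vanishing of the Aomoto–Betti numbers

We prove two colored Sylvester–Gallai theorems. The first contains the complex analogue of the Edelstein–Kelly theorem [EK], and $\mathcal A(m,m,4)$ shows that it is sharp.

Write $n_\alpha=|\mathcal A_\alpha|$. In this section weights depend only on the color, and we also write $x_\alpha$ for the weight of one element of color $\alpha$. For $i\in X$, let $b_{iX}$ be the total weight of the elements of $X$ whose color differs from that of $i$. For $i\in\mathcal A_\alpha$ we have
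$$\sum_{X\ni i}b_{iX}=x(\mathcal A)-n_\alpha x_\alpha .$$

**Theorem 4.1.** Color $\mathcal A$ with three colors, at least two of which occur. Suppose that every flat containing exactly two colors has at least three elements of each. Then $\ell\le4$.

*Proof.* Order the colors so that $n_1\ge n_2\ge n_3\ge0$. Use the weights
$$x_1=\xi=\frac{n_2+n_3}{n_1+n_3}\in(0,1],\qquad x_2=x_3=1 .$$
These three numbers satisfy the triangle inequalities. Put $T=x(\mathcal A)$.

Define $c_{iX}$ to be $0$, $\frac13b_{iX}$ or $\frac12(b_{iX}-x_i)$, according as $X$ contains one, two or three colors.

*Step 1: every flat satisfies $B_X+\frac12C_X\ge\sum_{i\in X\cap I}x_ic_{iX}$.*

This is trivial if $X$ has one color or is disjoint from $I$.

Suppose $X$ is whole and has three colors. By (2), $C_X\ge\sum|v_\alpha|^2-\sum_{i\in X} x_i^2$. Hence
$$B_X+\tfrac12C_X\ge\tfrac12\sum_{\alpha\ne\beta}a_\alpha a_\beta-\tfrac12\sum_{i\in X}x_i^2,$$
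which is the claim.

Suppose $X$ is whole and has two colors $\alpha,\beta$. By hypothesis, $\sum_{i\in X}x_i^2\le\frac13(a_\alpha^2+a_\beta^2)$. So (2) gives
$$B_X=a_\alpha a_\beta+v_\alpha\cdot v_\beta,\qquad C_X\ge\tfrac13a_\alpha a_\beta-v_\alpha\cdot v_\beta .$$
Hence $B_X+\frac12C_X\ge\frac76a_\alpha a_\beta+\frac12v_\alpha\cdot v_\beta\ge\frac23a_\alpha a_\beta$, which is the claim.

Suppose $X$ is cut, with $j\in X\setminus I$. Then $B_X=\sum_{i\in X\cap I}x_ib_i'$, where $b'_i=b_{iX}$ if $i$ has the color of $j$, and $b'_i=b_{iX}-x_j$ otherwise. It suffices to check $b_i'\ge c_{iX}$ in the second case. If $X$ has two colors, this holds because $x_j\le\frac13b_{iX}$. If $X$ has three colors, choose $h\in X$ of the third color. Then $b_{iX}+x_i\ge x_j+x_h+x_i\ge2x_j$, as required.

*Step 2: every $i$ satisfies $\sum_{X\ni i}c_{iX}\ge T/6$.*

Let $i$ have color $\alpha$, and let $\beta,\gamma$ be the other colors. At most $\min(n_\beta,n_\gamma)$ flats through $i$ have three colors. Each of these satisfies
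$$c_{iX}\ge\tfrac13b_{iX}-\tfrac16(3x_\alpha-x_\beta-x_\gamma)_+,$$
where $y_+=\max(y,0)$. Therefore
$$6\sum_{X\ni i}c_{iX}-T\ \ge\ T-2n_\alpha x_\alpha-\min(n_\beta,n_\gamma)\,(3x_\alpha-x_\beta-x_\gamma)_+ .$$
For $\alpha=1,2,3$, the right side equals respectively
$$n_3\big(\xi-(3\xi-2)_+\big),\qquad 0,\qquad \xi(n_2-n_3).$$
All three are nonnegative.

Combining the two steps with the average of (4) and (5), for $k=3$, gives
$$\frac T6\,x(I)\le\sum_X\Big(B_X+\frac12C_X\Big)<\frac56\lambda\,x(I)\le\frac{5T}{6\ell}\,x(I).$$
Hence $\ell<5$. ∎

**Proposition 4.2.** Color $\mathcal A$ with two colors, both of which occur. Suppose that whenever a two-colored flat has only one element of color $\alpha$, it has at least four elements of the other color $\beta$, and $n_\beta\le2n_\alpha$. Then $\ell\le3$.

*Proof.* Take $x_\alpha=1/n_\alpha$, so that $\lambda\le2/\ell$. In the exceptional situation of the statement, $x_\alpha\le2x_\beta$. We claim that every two-colored flat satisfies
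$$B_X+C_X\ge\tfrac12\sum_{i\in X\cap I}x_ib_{iX}.$$

Let $X$ be whole, with $m_1$ and $m_2$ elements of the two colors. By (3),
$$B_X+C_X\ge a_1a_2+\tfrac12\big(x_1^2m_1(m_1-2)+x_2^2m_2(m_2-2)\big)\ge a_1a_2 .$$
If $m_\alpha=1$, the last step uses $8x_\beta^2\ge x_\alpha^2$.

Let $X$ be cut, with $j\in X\setminus I$. It suffices to show $x(X\setminus\{i,j\})\ge\frac12b_{iX}$ for each $i\in X\cap I$. This is clear unless $j$ is the only element of its color in $X$. In that case the left side is at least $3x_i$, while $b_{iX}=x_j\le2x_i$.

Summing the claim and using (4) gives $\frac12<\lambda\le2/\ell$. ∎

**Corollary 4.3.** If $\ell\ge5$, then $\beta_3=0$. If $\ell\ge4$, then $\beta_p=0$ for all $p\ne3$.

*Proof.* By the Orlik–Solomon relations [PS2, Lemma 3.1], $\beta_p\ne0$ if and only if there is a nonconstant function $\tau:\mathcal A\to\mathbb F_p$ such that
$$p\mid m_X\quad\text{and}\quad\sum_{i\in X}\tau_i=0\qquad\text{for every flat $X$ on which $\tau$ is nonconstant.} \tag{7}$$
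Suppose such a $\tau$ exists.

If $p=3$, the numbers of elements of the three colors in such a flat are congruent modulo $3$. So Theorem 4.1 applies.

If $p=2$, both colors occur an even number of times in such a flat. So Proposition 4.2 applies.

If $p\ge5$, such a flat has at least five elements, and $\tau$ cannot be constant on all but one of them. If some fiber of $\tau$ has at least $n/3$ elements, apply Proposition 4.2 to this fiber and its complement. Otherwise some union of fibers has between $n/3$ and $2n/3$ elements, and we apply it to this union and its complement. ∎

## 5. Local systems over an arbitrary field

Let $\ell\ge3$. Let $\mathcal L$ be a full rank one local system over a field $K$, with character $\chi$, and suppose that $H^1(M,\mathcal L)\ne0$.

Since $M\cong\mathbb C^*\times\mathbb P(M)$, the Künneth formula shows that $\mathcal L$ descends to $\mathbb P(M)$ with the same $H^1$. A generic plane section does not change the fundamental group, the meridians $\gamma_i$, or the flats. So we may compute $H^1$ on the complement $U\subset\mathbb P^2$ of $n$ lines that are not all concurrent.

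Let $S\to\mathbb P^2$ be the blow-up of the points $X$ with $m_X\ge3$. Write $E_X$ for the exceptional curves, $H$ for the pullback of a general line, and $L_i$ for the strict transforms of the lines. The divisor $S\setminus U$ has normal crossings.

For the complex local systems attached to the Milnor fiber, the next inequality is due to Xie, Yu and Zheng [XYZ, Theorem 1.5].

**Proposition 5.1.** For all real numbers $y_1,\dots,y_n$,
$$\Big(\sum_iy_i\Big)^2\le\sum_{m_X\ge3}\Big(\sum_{i\in X}y_i\Big)^2 .$$

*Proof.* A cocycle $c$ representing a nonzero class defines an action $g\cdot a=\chi(g)a+c(g)$ of $\pi_1(U)$ on $K$ with no common fixed point. Every meridian has exactly one fixed point. Meridians generate the group, so two of them have different fixed points $a_1,a_2$.

Choose a finitely generated subring of $K$ over which the action is defined, which contains $a_1,a_2$, and in which $a_1-a_2$ and all $\chi(\gamma_i)-1$ are units. Reducing modulo a maximal ideal, we may assume that $K$ is finite. The action then defines a finite, possibly disconnected, cover of $U$. Let $\pi:Y\to S$ be its extension to a finite normal cover.

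The assertion is that $Z=\sum y_iL_i$ satisfies $Z^2\le0$. Suppose $Z^2>0$. We may assume that $Z$ is supported on one connected component $\Gamma$ of $\bigcup L_i$.

At any point of $\Gamma$, the local fundamental group of $U$ is abelian and contains a meridian of a line. It therefore has exactly one fixed point in $K$. So over each point of $\Gamma$ there is exactly one point at which $\pi$ is a local isomorphism. These points form a copy $\Gamma'$ of $\Gamma$ that is open and closed in $\pi^{-1}(\Gamma)$.

The component of $Y$ containing $\Gamma'$ has degree $\delta\ge2$ over $S$, because there is no common fixed point. On a resolution of this component, write $\pi^*Z=Z_1+Z_2$, where $Z_1$ is the part supported on $\Gamma'$. Then
$$Z_1\cdot Z_2=0,\qquad Z_1^2=Z^2>0,\qquad Z_2^2=(\delta-1)Z^2>0 .$$
This contradicts the Hodge index theorem. ∎

**Theorem 5.2.** If $H^1(M,\mathcal L)\ne0$ for some full $\mathcal L$, then $\ell\le5$.

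*Proof.* Suppose $\ell\ge6$. Apply Section 2 to the original arrangement, with one color and all weights equal to $1$. Put $s=|I|$ and $w=n-s$, so that $\lambda=s/r\le n/6$.

For $0<\xi\le1$, define
$$R(\xi)=\sum_{\substack{X\text{ whole}\\ m_X\ge3}}m_X^2+\sum_{\substack{X\text{ cut}\\ m_X\ge3}}(m_X-1+\xi)^2 .$$
A whole flat has $C_X\ge\frac12m_X(m_X-2)$ by (3), and a cut flat has $C_X=(m_X-1)(m_X-2)$. So each term of $R(\xi)$ is at most $6C_X$, and (4) gives $R(\xi)<6\lambda s$.

Apply Proposition 5.1 with $y_i=1$ on $I$ and $y_i=\xi$ off $I$. For $m\ge3$ we have $m^2\le\frac32m(m-1)$. Counting pairs, the flats disjoint from $I$ therefore contribute at most $\frac32\xi^2w^2$. Hence
$$s^2+2\xi sw-\tfrac12\xi^2w^2\le R(\xi)<6\lambda s. \tag{8}$$

If $w\le2s$, take $\xi=1$. The left side is at least $sn\ge6\lambda s$, a contradiction.

If $w>2s$, take $\xi=2s/w$. Then (8) reads $3s^2\le R(\xi)<6s^2/r$, so $r=1$. Thus $s\le n/6$ and $\xi\le\frac25$. Writing $m'=|X\cap I|\ge2$, each term of $R(\xi)$ is at most
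$$\big(m'+\tfrac25\big)^2\le\tfrac{72}{25}\,m'(m'-1).$$
Counting pairs in $I$ gives $R(\xi)\le\frac{72}{25}s^2<3s^2$, again a contradiction. ∎

## 6. Uniform bounds

Keep the setting of Section 5, now with $K=\mathbb C$.

**Lemma 6.1.** For $1\le\kappa\le2$,
$$\sum_Xm_X(m_X-\kappa)<\frac{4-\kappa}3\,n^2 .$$

*Proof.* Both sides are affine in $\kappa$, and the case $\kappa=1$ follows by counting pairs. The case $\kappa=2$ is a form of Langer's inequality [La], which we derive as in [dBP].

Fix a flat with $w$ elements, and put $s=n-w\ge1$. Any other flat with $m_X\ge3$ has $m'\ge m_X-1$ elements outside the fixed one, so $m_X^2\le\frac92m'(m'-1)$. Proposition 5.1 gives $(w+s)^2\le w^2+\frac92s^2$, that is, $w\le\frac74s$. So every flat has fewer than $2n/3$ elements, and $n>3$.

Apply Lemma 2.1 to the line arrangement, with all weights $1$. The inequality $|I|/r\le n/3$ now excludes $r=1$ and $r=2$. So $W=0$, and (3) and (4) give $\sum\frac12m_X(m_X-2)<n^2/3$. ∎

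Each locus $\{\chi:\dim H^1(U,\mathcal L_\chi)\ge d\}$ is a finite union of torsion translates of subtori [BW]. Fullness is an open condition. To bound the dimension we may therefore assume that $\chi$ has finite order $N$. Write
$$\chi(\gamma_i)=e^{2\pi\sqrt{-1}\,b_i},\qquad 0<b_i<1,\qquad b_X=\sum_{i\in X}b_i .$$

Let $\widetilde U\to U$ be the associated cyclic cover. It is given birationally by $z^N=\prod(f_i/f_0)^{Nb_i}$, where $f_0$ is a general linear form. The normalization of $S$ in this cover has cyclic quotient singularities. Let $Y$ be its minimal resolution, with the map $\pi:Y\to S$. The curves contracted by $\pi$ are rational.

Let $\Omega(b)$ be the space of holomorphic $1$-forms $\omega$ on $Y$ such that $z\omega$ is invariant under the deck group. It is the eigenspace of a faithful character. Put $h(b)=\dim\Omega(b)$. Replacing every $b_i$ by $1-b_i$ gives the same cover and the conjugate character.

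**Lemma 6.2.** $\dim H^1(U,\mathcal L)=h(b)+h(1-b)$.

*Proof.* Let $Y^\circ$ be obtained from $Y$ by removing the fibers over the crossing points of $S\setminus U$. The removed curves have negative definite intersection matrix, so their classes are independent. Hence $H^1(Y^\circ,\mathbb C)=H^1(Y,\mathbb C)$.

By the Gysin sequence, $H^1(Y^\circ)\to H^1(\widetilde U)$ is injective, and its cokernel embeds in the permutation representation on the components of $Y^\circ\setminus\widetilde U$. A component over $L_i$, or over $E_X$ with $i\in X$, is preserved by the nontrivial deck transformation defined by $\gamma_i$. So no faithful character occurs in the cokernel.

Now $H^1(U,\mathcal L)$ is the eigenspace of a faithful character in $H^1(\widetilde U)$. The Hodge decomposition of $H^1(Y)$ gives the formula. ∎

**Proposition 6.3.** Suppose $h=h(b)>0$. Let $\mathcal R$ be the set of flats for which $b_X$ is an integer $\ge2$. Then
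$$n^2\le\sum_{X\in\mathcal R}m_X^2, \tag{9}$$
$$\frac h{h+1}\,n^2\le\sum_{X\in\mathcal R}m_X^2\Big(1-\frac1{b_X}\Big). \tag{10}$$

*Proof.* For a curve $C\subset S$, define a positive semidefinite Hermitian form on $\Omega(b)$ by
$$q_C(\omega)=\int_{\pi^*C}\sqrt{-1}\,\omega\wedge\bar\omega .$$
The form $q_H$ is positive definite, because $H$ is represented by the pullback of the Fubini–Study form. We use $q_H$ as the inner product on $\Omega(b)$. Write $q_X=q_{E_X}$, and let $D_X$ be the corresponding positive semidefinite operator.

The reduced curves dominating $L_i$ are fixed pointwise by a nontrivial deck transformation, so $\omega$ restricts to zero on them. Thus $q_{L_i}=0$. For the same reason, $q_X=0$ if $b_X\notin\mathbb Z$.

If $b_X\in\mathbb Z$, the cover of $E_X$ is the possibly disconnected curve $y^N=\prod_{i\in X}(t-t_i)^{Nb_i}$. The form $\omega$ restricts to $g(t)\,dt/y$ with $g$ rational. Since this form is holomorphic, $g$ is a polynomial of degree at most $b_X-2$. Hence $\operatorname{rank}D_X\le b_X-1$. In particular $D_X=0$ unless $X\in\mathcal R$, and all sums over flats below run over $\mathcal R$.

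Since $L_i\equiv H-\sum_{X\ni i,\ m_X\geq3}E_X$, we get $\sum_{X\ni i}D_X=\mathrm{Id}$ for each $i$. Summing over $i$ gives
$$\sum_Xm_XD_X=n\,\mathrm{Id}. \tag{11}$$
The class
$$\pi_*[\sqrt{-1}\,\omega\wedge\bar\omega]=q_H(\omega)H-\sum_Xq_X(\omega)E_X$$
is nef, so its square is nonnegative. Hence
$$\sum_Xq_X(\omega)^2\le1\quad\text{for every unit vector }\omega. \tag{12}$$
Inequality (9) follows from (11), (12) and Cauchy–Schwarz.

For a Hermitian operator $D$ on $\mathbb C^h$, the mean of $\langle D\omega,\omega\rangle^2$ over the unit sphere is
$$\frac{(\operatorname{tr}D)^2+\operatorname{tr}(D^2)}{h(h+1)} .$$
Put $\tau_X=\operatorname{tr}D_X$. The rank bound gives $\operatorname{tr}(D_X^2)\ge\tau_X^2/(b_X-1)$. Averaging (12) therefore gives
$$\sum_X\tau_X^2\,\frac{b_X}{b_X-1}\le h(h+1).$$
By (11), $\sum m_X\tau_X=nh$. Cauchy–Schwarz now gives (10). ∎

Inequality (10) is an equality for the Hesse arrangement, both for $b_i=\frac12$, $h=1$ and for $b_i=\frac34$, $h=2$.

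**Proof of Theorem B(1).** Put $h=h(b)$ and $h'=h(1-b)$. For $X\in\mathcal R$ we have $b_X\le m_X-1$. We also have the identity
$$m^2\Big(1-\frac1{m-1}\Big)=\frac{10}9\,m\Big(m-\frac85\Big)-\frac{m(m-4)^2}{9(m-1)} .$$
So (10) and Lemma 6.1 with $\kappa=\frac85$ give $h/(h+1)<\frac89$. Thus $h\le7$, and likewise $h'\le7$. This settles the case where one of them is zero.

If both are positive, add the two inequalities (10). Since $\frac1{b_X}+\frac1{m_X-b_X}\ge\frac4{m_X}$, we obtain
$$\frac h{h+1}+\frac{h'}{h'+1}\le\frac2{n^2}\sum_Xm_X(m_X-2)<\frac43 .$$
So the smaller of $h,h'$ is $1$ and the larger is at most $4$. In every case $h+h'\le7$. ∎

## 7. The Milnor fiber

Let $\ell\ge3$, $N\mid n$ and $0<j<N$ with $\gcd(j,N)=1$. Then $e_N=\dim H^1(U,\mathcal L)$, where $\mathcal L$ has all $b_i=j/N$. By Lemma 6.2,
$$e_N=h(j/N)+h(1-j/N).$$
Here $b_X=jm_X/N$, so every $X\in\mathcal R$ satisfies $N\mid m_X$ and $jm_X\ge2N$.

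**Proof of Theorem B(2).** Suppose $h(j/N)>0$. If every $X\in\mathcal R$ had $m_X\ge6$, then (9) and Lemma 6.1 would give
$$n^2\le\tfrac32\sum_Xm_X(m_X-2)<n^2 .$$
So some $X\in\mathcal R$ has $m_X\le5$. This recovers the theorem of [XYZ] that $e_N=0$ for $N\ge6$. It also shows that $h(1/N)=0$ for $N\ge3$.

The terms on the right of (10) are $m_X(m_X-N/j)$. Lemma 6.1 gives the following bounds. In the row $j/N=3/5$ we use $m\ge5$.

| $j/N$ | upper bound for $m(m-N/j)$ | $h/(h+1)$ is less than | $h$ is at most |
|---|---|---|---|
| $1/2$ or $2/5$ | $m(m-2)$ | $2/3$ | $1$ |
| $3/5$ | $\frac{10}9m(m-2)$ | $20/27$ | $2$ |
| $2/3$ | $m(m-\frac32)$ | $5/6$ | $4$ |
| $3/4$ | $m(m-\frac43)$ | $8/9$ | $7$ |

Hence $e_2=2h(\frac12)\le2$, $e_3=h(\frac23)\le4$, $e_4=h(\frac34)\le7$ and $e_5=h(\frac25)+h(\frac35)\le3$. Therefore
$$b_1(F)=n-1+e_2+2e_3+2e_4+4e_5\le n+35.\qquad∎$$

**Proof of Theorem A.** Only $e_2,e_3,e_4,e_5$ can be nonzero, and $2,3,4,5$ are prime powers. So parts 1 and 2 follow from (1) and Corollary 4.3. The first assertion of part 3 is Theorem 5.2.

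It remains to compute $H_1(F,\mathbb Z)$ for $\ell\ge6$. Let $K$ be an algebraically closed field of characteristic $p>0$, and consider the Milnor fibration $F\to M\to\mathbb C^*$.

By the Wang sequence with twisted coefficients, an eigenspace of $\rho^*$ on $H^1(F,K)$ with eigenvalue different from $1$ is isomorphic to $H^1(M,\mathcal L)$ for a full local system $\mathcal L$. This group vanishes by Theorem 5.2. So $\rho^*$ is unipotent.

The untwisted Wang sequence is
$$0\to K\nu\to H^1(M,K)\to H^1(F,K)\xrightarrow{\ \rho^*-1\ }H^1(F,K)\xrightarrow{\ \partial\ }H^2(M,K),$$
and $\partial(\tau|_F)=\pm\,\nu\cup\tau$ for $\tau\in H^1(M,K)$.

If $\rho^*\ne1$, the image of $\rho^*-1$ contains a nonzero invariant class. This class is $\tau|_F$ for some $\tau\notin K\nu$, and exactness gives $\nu\cup\tau=0$. This contradicts $\beta_p=0$.

So $\rho^*=1$ and $\dim H^1(F,K)=n-1$ for every $p$. Since also $b_1(F)=n-1$, the universal coefficient theorem gives $H_1(F,\mathbb Z)\cong\mathbb Z^{n-1}$. ∎
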